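\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\em Proof.}}{\hfill$\Box$\vspace{2ex}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title{\bf On the Brascamp-Lieb Inequality in Lorentz Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for a Brascamp-Lieb form, with arbitrary linear maps, to be bounded on a product of Lorentz spaces. The condition is an entropy inequality attached to a chain of critical subspaces. For Lorentz refinements of the Lebesgue inequality it reduces to finitely many linear inequalities. In general it does not: data with two simple factors already contain the arithmetic Kakeya problem, every linear entropy inequality occurs, and no algorithm decides whether a given Lorentz bound holds.
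\end{abstract}

\section{Introduction}

A standard way to estimate a multilinear fractional integral is to regard each singular factor as a function in a weak $L^p$ space; see O'Neil \cite{oneil63}, Christ \cite{christ} and Brown-Lee-Ott \cite{BLO}. Shi, Wu and Yan \cite{SWY} used this idea to find all Lebesgue bounds, with exponents in $(1,\infty)$, for the correlation kernels $\prod_{i<j}|x_i-x_j|^{-\alpha_{ij}}$. This paper treats the general problem behind such results. Let $B_j:E\to E_j$, $1\le j\le m$, be linear surjections between nonzero Euclidean spaces. For which $1\le p_j<\infty$ and $0<r_j\le\infty$ does
\begin{equation}\label{main}
\Lambda(f_1,\dots,f_m):=\int_E\prod_{j=1}^m f_j(B_jx)\,dx\le C\prod_{j=1}^m\|f_j\|_{L^{p_j,r_j}(E_j)}
\end{equation}
hold for all nonnegative $f_j$? Throughout we write $\theta_j=1/p_j$ and $\rho_j=1/r_j$.

For $r_j=p_j$ this is the Brascamp-Lieb inequality. Bennett, Carbery, Christ and Tao \cite{BCCT} proved that it holds exactly when the defect
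\[
\Delta(V)=\sum_j\theta_j\dim B_jV-\dim V
\]
vanishes for $V=E$ and is nonnegative for all subspaces $V$. A subspace is {\em critical} if $\Delta(V)=0$, and the datum $(B_j,p_j)$ is {\em simple} if only $0$ and $E$ are critical. For simple data, Christ (see the appendix to \cite{perry}) obtained (\ref{main}) when $\sum\rho_j\ge1$, and Bez, Lee, Nakamura and Sawano \cite{BLNS} showed that this condition is necessary. For other data there are results on special forms, such as O'Neil's theorem on tensor products \cite{oneil68} and the critical cases in \cite{SWY}, but we know of no general criterion.

To state one, take a maximal chain of critical subspaces $0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_s=E$ and put
\[
d_{ij}=\dim B_jV_i-\dim B_jV_{i-1},\qquad S_j=\{i:d_{ij}>0\},\qquad \ell_j(t)=\sum_{i\in S_j}d_{ij}t_i\quad(t\in\Z^s).
\]
All random variables in this paper take finitely many values, $H$ is Shannon entropy, and logarithms have base $2$. For a random variable $Y$ with probability mass function $P$, let
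\[
\iota(Y)=\lfloor-\log P(Y)\rfloor ,
\]
which is an integer-valued function of $Y$. For a random vector $T$ in $\Z^s$, let $T_S=(T_i)_{i\in S}$ and
\begin{equation}\label{F}
K_j=\ell_j(T)+\iota(T_{S_j}),\qquad
\cF(T)=\sum_{j=1}^m\Big[\frac1{p_j}H(T_{S_j}\mid K_j)+\frac1{r_j}H(K_j)\Big]-H(T).
\end{equation}

\begin{theorem}\label{T1}
Let $1\le p_j<\infty$ and $0<r_j\le\infty$. Then {\rm(\ref{main})} holds with a finite constant if and only if the following three conditions are satisfied.

$(i)$ $\Delta(E)=0$.

$(ii)$ $\Delta(V)\ge0$ for every subspace $V$ of $E$.

$(iii)$ For one, and then for every, maximal chain of critical subspaces, $\inf_T\cF(T)>-\infty$.
\end{theorem}

Thus, once $(i)$ and $(ii)$ hold, the answer depends on the maps only through the integer matrix $(d_{ij})$. One may think of $2^{T_i}$ as a length scale in the direction $V_i/V_{i-1}$, and of $2^{K_j}$ as the measure of a level set of $f_j$. For all refinements of the Lebesgue inequality, condition $(iii)$ can be made explicit.

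\begin{coro}\label{C2}
Assume $(i)$ and $(ii)$. Suppose that for each $j$ either $r_j\ge p_j$ or $|S_j|=1$. Then {\rm(\ref{main})} holds if and only if
\begin{equation}\label{cover}
\sum_{j:\,B_jV_i\ne B_jV_{i-1}}\frac1{r_j}\ge1\qquad\text{for }i=1,\dots,s.
\end{equation}
\end{coro}

The case $s=1$ is the theorem of \cite{perry,BLNS}. The corollary also explains two features of \cite[Theorem 1.1]{SWY}. Work in dimension one and give the kernel factors $r=\infty$. The subspace $\{x_i=x_j\text{ for }i,j\in I\}$ cannot be critical, since only kernel factors see the quotient by it. If $\{x_i=0\text{ for }i\in I\}$ is critical, then (\ref{cover}) forces $\sum_{i\notin I}1/p_i\ge1$.

For general exponents, the terms $\iota$ in (\ref{F}) matter only on the boundary. Fix a datum satisfying $(i)$ and $(ii)$, and let $\cR$ be the set of $\rho\in[0,\infty)^m$ for which (\ref{main}) holds. Let $\cE$ be the closed convex set of $\rho\in[0,\infty)^m$ such that
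\begin{equation}\label{F0}
\cF_0(T):=\sum_{j=1}^m\big[\theta_jH(T_{S_j}\mid \ell_j(T))+\rho_jH(\ell_j(T))\big]-H(T)\ge0\qquad\text{for all }T.
\end{equation}

\begin{theorem}\label{T3}
We have $\cR\subseteq\cE$. If $\rho\in\cE$ and $0\le\lambda<1$, then $\theta+\lambda(\rho-\theta)\in\cR$. In particular, $\cE$ is the closure of $\cR$, and $\cR$ contains the interior of $\cE$.
\end{theorem}

One would like to replace these conditions by a finite list of inequalities, as in the Lebesgue case. The remaining theorems show what stands in the way. For a finite set $R$ of at least two nonzero integers, let $\beta(R)$ be the least constant such that
\[
H(X)\le\beta(R)\max_{b\in R}H(X+bY)
\]
for all integer random variables $X,Y$. The arithmetic Kakeya conjecture of Katz and Tao \cite{KT} says that $\inf_R\beta(R)=1$; this is \cite[Conjecture 2]{GR} after a change of variables. It implies that Besicovitch sets have full upper Minkowski dimension in every $\R^n$.

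\begin{theorem}\label{T4}
For each $R$ there are an explicit datum with $s=2$ and a set $J_0$ of indices with the following property. Among all exponents for which {\rm(\ref{main})} holds, with $r_j=\infty$ for $j\in J_0$ and $1\le r_j\le p_j$ for $j\notin J_0$, the minimum of $\sum_j1/r_j$ equals $(1+\beta(R))/2$.
\end{theorem}

So the arithmetic Kakeya conjecture holds if and only if these minima come arbitrarily close to $1$, the threshold for simple data.

A {\em coordinate datum} consists of coordinate projections $B_jx=(x_i)_{i\in S_j}$ on $\R^s$ and exponents $1<p_j<\infty$ with $\sum_{j:i\in S_j}\theta_j=1$ for each $i$. The Lebesgue inequality for such data is Finner's extension \cite{finner} of the H\"older and Loomis-Whitney inequalities. Its Lorentz version contains all linear entropy inequalities.

\begin{theorem}\label{T5}
Given integer matrices $L_1,\dots,L_q$ with $n$ columns, one can compute a coordinate datum and an affine map $\rho:[-1,1]^q\times[0,1]\to[0,1]^m$, both rational, such that $\rho(a,\gamma)\in\cR$ if and only if
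\begin{equation}\label{Phi}
\Phi(X)=\sum_{\nu=1}^qa_\nu H(L_\nu X)-\gamma H(\iota(X_1))
\end{equation}
is bounded below over all random vectors $X$ in $\Z^n$. In particular, $\rho(a,0)\in\cR$ if and only if $\sum_\nu a_\nu H(L_\nu X)\ge0$ for all $X$.
\end{theorem}

\begin{theorem}\label{T6}
$(a)$ There is a coordinate datum for which $\cR$ is not closed.

$(b)$ There is a coordinate datum for which neither $\cR$ nor its closure is a polyhedron.

$(c)$ No algorithm decides, given a coordinate datum with rational $p_j$ and rational numbers $1/r_j\in[0,1]$, whether {\rm(\ref{main})} holds.
\end{theorem}

In Lebesgue spaces, by contrast, the admissible exponents for rational maps form a computable polytope; see Christ-Demmel-Knight-Scanlon-Yelick \cite{CDKSY} and Garg-Gurvits-Oliveira-Wigderson \cite{GGOW}. Part $(c)$ shows that no effectively checkable condition can replace $(iii)$ in Theorem \ref{T1}.

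Several of our tools come from earlier work. Factoring through a critical subspace is due to Carlen-Lieb-Loss \cite{CLL} and \cite{BCCT}. Perturbing the exponents of a simple datum is Christ's idea in \cite{perry}. Iterated rearrangements were studied by Blozinski \cite{bloz}. The duality between Lebesgue norms and entropy, which Lemma \ref{dual} extends to Lorentz norms, was developed in this setting by Carlen and Cordero-Erausquin \cite{CC}. Word problems have been encoded in entropy constraints by Li \cite{Li}, K\"uhne-Yashfe \cite{KY} and Yashfe \cite{Y}. We follow that strategy with an additive encoding, and use none of their theorems.

As to notation, $f^*$ is the decreasing rearrangement and $\|f\|_{p,r}=\|x^{1/p}f^*(x)\|_{L^r(dx/x)}$. Mutual information is denoted by $I(\cdot\,;\cdot)$. Constants $C$ may change from line to line, and never depend on the functions or random variables.

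Section 2 turns condition $(iii)$ into a discrete inequality. The necessity and sufficiency parts of Theorem \ref{T1} occupy \S3 and \S4, and \S5 contains Corollary \ref{C2} and Theorem \ref{T3}. Theorems \ref{T4}, \ref{T5} and \ref{T6} are proved in \S6, \S7 and \S8. The appendix supplies a fact about semigroups used in \S8.

\section{Preliminaries}

We use the finiteness theorem of \cite{BCCT} in the following form.

\begin{theorem}\label{bcct}
Let $A_j:U\to U_j$ be linear surjections and $\eta_j>0$. The inequality
\[
\int_U\prod_jg_j(A_jx)^{\eta_j}dx\le C\prod_j\Big(\int g_j\Big)^{\eta_j}
\]
holds for all $g_j\ge0$ if and only if $\dim V\le\sum_j\eta_j\dim A_jV$ for all subspaces $V$, with equality for $V=U$.
\end{theorem}

Note that $H(Y)-1<\E\,\iota(Y)\le H(Y)$. Comparison with a geometric distribution gives, for an integer random variable $D$,
\begin{equation}\label{geo}
H(D)\le\log(1+\E|D|)+3,\qquad\text{and}\qquad H(D)\le\E D+1\quad\text{if }D\ge0.
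\end{equation}

\begin{lemma}\label{shift}
Let $Y'$ be a function of $Y$, and suppose that $Y'$ and $\iota(Y)$ together determine $Y$. Then there is an integer-valued function $D\ge0$ of $Y$ such that $\E D\le4$ and $(Y',D)$ determines $Y$. In particular $H(Y\mid Y')\le5$.
\end{lemma}

\begin{proof}
Let $\iota_0$ be the least value of $\iota(Y)$ on the fibre of $Y'$, and put $D=\iota(Y)-\iota_0$. The fibre has probability at least $2^{-\iota_0-1}$. It contains at most one value of $Y$ with $D=h$, and this value has probability at most $2^{-\iota_0-h}$. So $\PP(D=h)\le2^{1-h}$ and $\E D\le 4$. Now apply (\ref{geo}).
\end{proof}

\begin{lemma}\label{code}
Fix finitely many integer matrices $L_\nu$ with $n$ columns.

$(a)$ If $X=(X_1,\dots,X_n)$ has entries in $\Z^k$, there is a random vector $X'$ in $\Z^n$ with $H(L_\nu X')=H(L_\nu X)$ for all $\nu$.

$(b)$ If $\sum a_\nu H(L_\nu X)\ge-C\log(2+H(X))$ for all $X$ in $\Z^n$, then $\sum a_\nu H(L_\nu X)\ge0$ for all $X$.
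\end{lemma}

\begin{proof}
For $(a)$, apply to each entry the homomorphism $z\mapsto\sum_iM^iz_i$. For large $M$ it is injective on any given finite set. For $(b)$, include the identity among the matrices, apply $(a)$ to $k$ independent copies of $X$, and let $k\to\infty$.
\end{proof}

The next lemma expresses a Lorentz norm through entropy.

\begin{lemma}\label{dual}
Let $\mu$ be a measure on a countable set with $\mu\{y\}=2^{\ell(y)}$, $\ell(y)\in\Z$. Let $Y$ be a random point of this set and $K=\ell(Y)+\iota(Y)$. Then, with $\theta=1/p$ and $\rho=1/r$,
\[
\sup_{\varphi\ge0}\big\{\E\log\varphi(Y)-\log\|\varphi\|_{L^{p,r}(\mu)}\big\}
=-\theta\,\E\ell(Y)-\theta H(Y\mid K)-\rho H(K)+O(1),
\]
where the error depends only on $p$ and $r$.
\end{lemma}

\begin{proof}
Put $L=K-\iota(K)$. Lemma \ref{shift} gives $H(K)=H(L)+O(1)$. Also $\E L=\E\ell(Y)+H(Y\mid K)+O(1)$. So we must show that the supremum is $-\theta\E L-\rho H(L)+O(1)$.

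Let $A_k$ be the set of values of $Y$ for which $K=k$. On $A_k$ we have $2^{-k-1}\mu\{y\}<\PP(Y=y)\le2^{-k}\mu\{y\}$. Hence
\begin{equation}\label{flat}
2^{L-1}<\mu(A_K)<2^{L+1},\qquad \PP(Y=y\mid K=k)\le2\mu\{y\}/\mu(A_k).
\end{equation}
Below we use twice that convolution with an exponentially decaying sequence is bounded on $\ell^u(\Z)$ for every $0<u\le\infty$.

For the upper bound, take $a=p/2$ and
\[
b_l=2^{\theta l}\Big(2^{1-l}\int_0^{2^{l-1}}\varphi^*(x)^a\,dx\Big)^{1/a}.
\]
Splitting the integral dyadically gives $\|b\|_{\ell^r}\le C\|\varphi\|_{p,r}$. By (\ref{flat}), $\E[\varphi(Y)^a\mid K]\le2(2^{-\theta L}b_L)^a$. Jensen's inequality now yields
\[
\E\log\varphi(Y)\le\E\log b_L-\theta\E L+C,\qquad \E\log b_L+\rho H(L)\le\log\|b\|_{\ell^r},
\]
and the upper bound follows.

For the lower bound, let $D$ be given by Lemma \ref{shift} for the pair $K,L$. The set $F_{l,h}$ of values of $Y$ with $L=l$ and $D=h$ is empty or equal to one $A_k$, so $\mu(F_{l,h})\le2^{l+1}$. Put
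\[
\varphi_h=\sum_la_l2^{-\theta l}\chi_{F_{l,h}},
\]
where $a_l=\PP(L=l)^\rho$ on the range of $L$ and $a_l=0$ elsewhere. Then $\varphi_h^*(2^{l+2})\le\sum_{l'>l}a_{l'}2^{-\theta l'}$, so $\|\varphi_h\|_{p,r}\le C\|a\|_{\ell^r}=C$. If $c=c(p,r)$ is large, the quasi-triangle inequality shows that $\varphi=\sum_h2^{-ch}\varphi_h$ also has bounded norm. Finally $\E\log\varphi(Y)=-c\,\E D-\theta\E L-\rho H(L)$, and $\E D\le4$.
\end{proof}

Let $\mu_j$ be the measure on $\Z^{S_j}$ with $\mu_j\{t\}=2^{\ell_j(t)}$.

\begin{prop}\label{disc}
The functional $\cF$ is bounded below if and only if, for all $\varphi_j\ge0$,
\begin{equation}\label{D}
\sum_{t\in\Z^s}\prod_{j=1}^m2^{\theta_j\ell_j(t)}\varphi_j(t_{S_j})\le C\prod_{j=1}^m\|\varphi_j\|_{L^{p_j,r_j}(\mu_j)}.
\end{equation}
\end{prop}

\begin{proof}
For $G\ge0$ we have $\log\sum_tG(t)=\sup_T\{H(T)+\E\log G(T)\}$. So the logarithm of the best constant in (\ref{D}) is
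\[
\sup_T\Big\{H(T)+\sum_j\theta_j\E\ell_j(T)+\sum_j\sup_{\varphi_j}\big[\E\log\varphi_j(T_{S_j})-\log\|\varphi_j\|_{p_j,r_j}\big]\Big\}.
\]
By Lemma \ref{dual} this equals $-\inf_T\cF(T)+O(1)$.
\end{proof}

\section{Necessity Part of Theorem \ref{T1}}

Assume (\ref{main}). For any set $Q$ we may take $f_j=\chi_{B_jQ}$, which gives $|Q|\le C\prod|B_jQ|^{\theta_j}$. Balls of all radii give $(i)$. Unit neighbourhoods of large balls in $V$ give $(ii)$.

Fix any maximal chain of critical subspaces. Choose decompositions $E=\bigoplus_iU_i$ and $E_j=\bigoplus_{i\in S_j}U_{ij}$ with
\[
V_i=\bigoplus_{i'\le i}U_{i'},\qquad B_jV_i=\bigoplus_{i'\le i}U_{i'j}.
\]
Then $B_j$ is block upper triangular, with surjective diagonal blocks $A_{ij}:U_i\to U_{ij}$, and $\dim U_{ij}=d_{ij}$. For a subspace $W\subseteq U_i$ we have
\[
\sum_j\theta_j\dim A_{ij}W-\dim W=\Delta(V_{i-1}\oplus W).
\]
By maximality of the chain, each datum $(A_{ij},p_j)_{j:i\in S_j}$ is therefore simple, and
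\begin{equation}\label{dim}
\dim U_i=\sum_j\theta_jd_{ij}.
\end{equation}

We first remove the off-diagonal blocks. Let $\delta_\lambda$ and $\delta_{\lambda,j}$ multiply $U_i$ and $U_{ij}$ by $\lambda^{-i}$. By (\ref{dim}), $\det\delta_\lambda=\prod_j(\det\delta_{\lambda,j})^{\theta_j}$. Hence (\ref{main}) holds, with the same constant, for the maps $\delta_{\lambda,j}^{-1}B_j\delta_\lambda$. As $\lambda\to\infty$ these tend to $A_j=\bigoplus_iA_{ij}$. By Fatou's lemma, (\ref{main}) holds for the maps $A_j$ and all lower semicontinuous $f_j$.

Choose an open ball $O_i\subset U_i$ on which $|x|$ and all $|A_{ij}x|$, $i\in S_j$, are positive and vary by a factor less than $2$. The sets $2^tO_i$, $t\in\Z$, are disjoint, and so are the open sets $2^tA_{ij}O_i$. Given $\varphi_j\geq 0$, let $f_j$ equal $\varphi_j(t)$ on $\prod_{i\in S_j}2^{t_i}A_{ij}O_i$ for $t\in\Z^{S_j}$, and $0$ elsewhere. This product set has measure $c_j\mu_j\{t\}$, so $\|f_j\|_{p_j,r_j}=c_j^{\theta_j}\|\varphi_j\|_{L^{p_j,r_j}(\mu_j)}$. By (\ref{dim}), the set $\prod_i2^{t_i}O_i$ has measure $c\prod_j2^{\theta_j\ell_j(t)}$. Integrating over the union of these sets gives (\ref{D}). Condition $(iii)$ follows from Proposition \ref{disc}.

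\section{Sufficiency Part of Theorem \ref{T1}}

We begin with a rearrangement inequality for one simple factor.

\begin{lemma}\label{simple}
Let $A_j:U\to U_j$, $j\in J$, with exponents $p_j$, be a simple datum satisfying $(i)$ and $(ii)$, and let $d_j=\dim U_j>0$. There is $\varepsilon>0$ such that, for bounded $g_j\ge0$ of compact support,
\[
\int_U\prod_jg_j(A_jx)\,dx\le C\sum_{u\in\Z^J}2^{-\varepsilon|u|}\sum_{t\in\Z}\prod_j2^{\theta_j(d_jt+u_j)}g_j^*(2^{d_jt+u_j}).
\]
\end{lemma}

\begin{proof}
Only finitely many distinct subspace inequalities occur, and they are strict for proper nonzero subspaces. So Theorem \ref{bcct} applies to $\eta=\theta+w$ for all small $w$ orthogonal to $d=(d_j)$. Let $w$ run through $0$ and small positive and negative multiples of an orthonormal basis of $d^\perp$. For $k\in\Z^J$ and sets $F_j$ with $|F_j|\le2^{k_j+1}$ we obtain
\[
\int_U\prod_j\chi_{F_j}(A_jx)\,dx\le C\min_w2^{(\theta+w)\cdot k}\le C\,2^{\theta\cdot k-\varepsilon\,{\rm dist}(k,\R d)}.
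\]
Almost everywhere, $g_j\le\sum_{l\in\Z}g_j^*(2^l)\chi_{\{g_j>g_j^*(2^{l+1})\}}$, and the $l$-th set has measure at most $2^{l+1}$. Expand the product. Then write each $k$ as $td+u$ with $t\in\Z$ and $|u|\le{\rm dist}(k,\R d)+|d|$.
\end{proof}

Assume $(i)$, $(ii)$, and $(iii)$ for some chain, and use the coordinates of \S3. By monotone convergence we may take the $f_j$ bounded and compactly supported. Rearrange $f_j$ decreasingly in the variables $U_{ij}$, $i\in S_j$, one after another in increasing order of $i$. Call the result $f_j^\#$. It is a function on $(0,\infty)^{S_j}$, and it is equimeasurable with $f_j$ by Fubini's theorem. It is nonincreasing in each variable, because rearrangement preserves order.

Apply Lemma \ref{simple} to the integral over $x_1\in U_1$, with $x_2,\dots,x_s$ fixed. The off-diagonal blocks only translate the $U_{1j}$ variable, so they do not affect the rearrangement in that variable. What remains is a sum of block triangular forms in $x_2,\dots,x_s$. After $s$ such steps,
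\begin{equation}\label{iter}
\Lambda(f_1,\dots,f_m)\le C\sum_u2^{-\varepsilon|u|}\sum_{t\in\Z^s}\prod_j2^{\theta_j\ell_j(t)}\varphi_{j,u}(t_{S_j}).
\end{equation}
Here $u=(u_{ij})_{i\in S_j,\,1\le j\le m}$ runs over integer arrays, and
\[
\varphi_{j,u}(t)=2^{\theta_j\sigma_j}f_j^\#\big((2^{d_{ij}t_i+u_{ij}})_{i\in S_j}\big),\qquad\sigma_j=\sum_{i\in S_j}u_{ij}.
\]
For fixed $u$, the boxes $\prod_{i\in S_j}(2^{d_{ij}t_i+u_{ij}-1},2^{d_{ij}t_i+u_{ij}}]$ are disjoint. The box indexed by $t$ has measure $2^{\sigma_j-|S_j|}\mu_j\{t\}$, and on it $f_j^\#\ge2^{-\theta_j\sigma_j}\varphi_{j,u}(t)$. Therefore
\[
\|\varphi_{j,u}\|_{L^{p_j,r_j}(\mu_j)}\le2^{\theta_j|S_j|}\|f_j\|_{p_j,r_j}
\]
uniformly in $u$. Apply (\ref{D}) to the inner sum in (\ref{iter}) and sum over $u$. This proves (\ref{main}) and completes the proof of Theorem \ref{T1}.

\section{Explicit conditions and the closure of the admissible range}

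Put $c_j=\rho_j-\theta_j$ and $\delta(T)=\sum_j\theta_jH(T_{S_j})-H(T)$. Then
\begin{equation}\label{split}
\cF(T)=\delta(T)+\sum_jc_jH(K_j),\qquad\cF_0(T)=\delta(T)+\sum_jc_jH(\ell_j(T)).
\end{equation}
By (\ref{geo}), $H(\iota(T_{S_j}))\le\log(1+H(T))+3$, so $|\cF(T)-\cF_0(T)|\le C\log(2+H(T))$. Lemma \ref{code} then shows that
\begin{equation}\label{logE}
\rho\in\cE\quad\Longleftrightarrow\quad\cF(T)\ge-C\log(2+H(T))\ \text{ for some $C$ and all }T.
\end{equation}
In particular $\cR\subseteq\cE$.

Order the coordinates of $T$ in any way, and let $h_i$ be the entropy of $T_i$ given the preceding ones. Then $H(T)=\sum_ih_i$ and $H(T_S)\ge\sum_{i\in S}h_i$. This gives Shearer's inequality: $H(T)\le\sum_jw_jH(T_{S_j})$ if $w_j\ge0$ and $\sum_{j:i\in S_j}w_j\ge1$ for all $i$.

\medskip
\noindent{\bf Proof of Corollary \ref{C2}.} Necessity follows from (\ref{F0}) with $T$ supported on the $i$-th axis. Conversely, if $c_j\le0$ then $c_jH(K_j)\ge c_jH(T_{S_j})$. If $|S_j|=1$ then $H(K_j)=H(T_{S_j})+O(1)$ by Lemma \ref{shift}. So $\cF(T)\ge\sum_j\rho_jH(T_{S_j})-H(T)-C$, and Shearer's inequality applies.\hfill$\Box$

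\medskip
\noindent{\bf Proof of Theorem \ref{T3}.} It remains to prove the second assertion. The plan is to absorb the terms $\iota(T_{S_j})$ into a translation of $T$, with an error controlled by $\delta=\delta(T)$.

Let $\Theta_i=\sum_{j:i\in S_j}\theta_j$. Since $d_{ij}\le\dim U_i$, (\ref{dim}) gives $\Theta_i\ge1$. If $\Theta_i=1$, all $A_{ij}$ with $i\in S_j$ are isomorphisms and every subspace of $U_i$ is critical. In that case $\dim U_i=1$, and $d_{ij}=1$ whenever $i\in S_j$. For any ordering,
\[
\delta=\sum_i(\Theta_i-1)h_i+\sum_j\theta_j\Big(H(T_{S_j})-\sum_{i\in S_j}h_i\Big),
\]
and all terms are nonnegative. Putting $i$ first, or $S_j$ last, we get
\begin{equation}\label{def}
(\Theta_i-1)H(T_i)\le\delta,\qquad\theta_j\,I(T_{S_j};T_{S_j^c})\le\delta.
\end{equation}

Partition $\{1,\dots,s\}$ into blocks $P$, the atoms of the Boolean algebra generated by the $S_j$. The function $S\mapsto I(T_S;T_{S^c})$ is nonnegative, submodular and invariant under complementation. So (\ref{def}) gives $I(T_P;T_{P^c})\le C\delta$ for each block. Let $Z_j$ be the logarithm of the probability of the observed value of $T_{S_j}$ divided by the product of the probabilities of the observed values of $T_P$, $P\subseteq S_j$. By the chain rule,
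\[
\E Z_j=\sum_{P\subseteq S_j}H(T_P)-H(T_{S_j})\le\sum_PI(T_P;T_{P^c})\le C\delta.
\]
Moreover $\E2^{-Z_j}\le1$, so the negative part of $Z_j$ has mean at most $1$. Thus
\begin{equation}\label{add}
\E\Big|\iota(T_{S_j})-\sum_{P\subseteq S_j}\iota(T_P)\Big|\le C(1+\delta).
\end{equation}

Pick an index $i(P)$ in each block and put $T'=T+\sum_P\iota(T_P)e_{i(P)}$. Then $T'_P$ is a function of $T_P$, and $H(T_P\mid T_P')\le5$ by Lemma \ref{shift}. Hence $|\delta(T')-\delta|\le C$. Next,
\[
\ell_j(T')=\ell_j(T)+\sum_{P\subseteq S_j}d_{i(P)j}\,\iota(T_P).
\]
The number $\Theta_i$ is constant on each block. If it is $1$, then $d_{i(P)j}=1$. If it exceeds $1$, then $\E\iota(T_P)\le C\delta$ by (\ref{def}). With (\ref{add}) this gives $\E|K_j-\ell_j(T')|\le C(1+\delta)$. By (\ref{geo}),
\[
|H(K_j)-H(\ell_j(T'))|\le C\log(2+\delta).
\]
Now let $\rho\in\cE$, so that $\sum_jc_jH(\ell_j(T'))\ge-\delta(T')$. The functional $\cF$ belonging to $\theta+\lambda(\rho-\theta)$ is
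\[
\delta+\lambda\sum_jc_jH(K_j)\ge(1-\lambda)\delta-C\log(2+\delta).
\]
This is bounded below, and Theorem \ref{T1} finishes the proof.\hfill$\Box$

\section{Proof of Theorem \ref{T4}}

For a large integer $a$, put $d_b=a+2|R|b$ for $b\in R\cup\{0\}$, and $N=2a+\sum_{b\in R}b$. Then $1\le d_b<N$. Let
\[
U=\Big\{y\in\R^{\Z/(N+1)}:\sum_hy_h=0\Big\},\qquad E=\R^2\oplus U.
\]
The indices are the pairs $j=(b,h)$ with $b\in R\cup\{0\}$ and $h\in\Z/(N+1)$, and $J_0$ consists of those with $b=0$. Choose pairwise independent linear forms $\lambda_j$ on $\R^2$, and define
\[
B_{b,h}(x,y)=(\lambda_{b,h}(x),y_h,\dots,y_{h+d_b-1}),\qquad
\theta_{0,h}=\frac3{2(N+1)},\qquad\theta_{b,h}=\frac1{2|R|(N+1)}\quad(b\in R).
\]
Then $\sum\theta_{b,h}=2$ and $\sum\theta_{b,h}d_b=N$.

The datum on $\R^2$ is simple, because a line is annihilated by at most one $\lambda_j$ and $\theta_j<1$. To see that the datum on $U$ is simple, let $0\ne V\subsetneq U$. Let $\phi(d)$ be the average over $h$ of the rank of $y\mapsto(y_h,\dots,y_{h+d-1})$ on $V$. Submodularity of rank shows that $\phi$ is concave, and $\phi(N)=\dim V$. At least $\dim V+1$ coordinates are not identically zero on $V$, so
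\[
\phi(1)\ge\frac{\dim V+1}{N+1}>\frac{\dim V}N.
\]
Hence $\phi(d)>d\dim V/N$ for $1\le d<N$, and $\sum\theta_{b,h}\phi(d_b)>\dim V$ as required. By Theorem \ref{bcct} and Fubini's theorem, the direct sum satisfies $(i)$ and $(ii)$. The chain $0\subset\R^2\subset E$ is maximal, with $S_j=\{1,2\}$ and $\ell_{b,h}(t)=t_1+d_bt_2$.

Take exponents as in the theorem, and put $w_b=2\sum_h(\rho_{b,h}-\theta_{b,h})\ge0$ for $b\in R$. Then $\sum_j\rho_j=\frac12+\frac12\sum_bw_b$. We claim that (\ref{main}) is equivalent to
\begin{equation}\label{sd}
H(X)\le\sum_{b\in R}w_bH(X+bY)\qquad\text{for all integer random variables }X,Y.
\end{equation}
Indeed, with $X=T_1+aT_2+\iota(T)$ and $Y=2|R|T_2$, formula (\ref{split}) reads
\[
\cF(T)=H(T)-\tfrac32H(X)+\tfrac12\sum_bw_bH(X+bY).
\]
Since $H(T)\ge H(X)$, (\ref{sd}) implies $\cF\ge0$.

Conversely, assume (\ref{main}). Applying (\ref{F0}) to $T=(2|R|X-aY,\,Y)$ gives (\ref{sd}) whenever $Y$ is a function of $X$. We remove this restriction by Ruzsa's argument with type classes \cite{ruzsa,GR}. By continuity we may assume that $(X,Y)$ has rational probabilities. For suitable large $k$, let $G$ be the set of $(x,y)\in\Z^k\times\Z^k$ whose empirical distribution is the law of $(X,Y)$. The image of $G$ under $x+by$ consists of all sequences whose empirical distribution is the law of $X+bY$. So it has $2^{kH(X+bY)+o(k)}$ elements, also for $b=0$. Keep one point of $G$ above each $x$ and take the uniform distribution on these points. By Lemma \ref{code} the restricted inequality applies to it. Dividing by $k$ and letting $k\to\infty$ gives (\ref{sd}).

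Finally, the least value of $\sum w_b$ in (\ref{sd}) is $\beta=\beta(R)$. It is clearly at least $\beta$. In the other direction, the closure of the set of positive multiples of the vectors $(H(X+bY))_{b\in R\cup\{0\}}$ is a convex cone, by Lemma \ref{code} applied to independent variables. It misses the open convex cone $\{z:z_0>\beta z_b\text{ for all }b\in R\}$. Separation gives $\omega_b\ge0$ with sum $1$ such that (\ref{sd}) holds for $w_b=\beta\omega_b$. Since $\beta\le2$, the corresponding numbers $\rho_{b,h}=\theta_{b,h}+w_b/(2N+2)$ lie in $[\theta_{b,h},1]$.\hfill$\Box$

\section{Proof of Theorem \ref{T5}}

For a set $A$ of coordinates of an integer random vector $X$, write $\Sigma_A=\sum_{i\in A}X_i$ and $K_A=\Sigma_A+\iota(X_A)$. For a coordinate datum the standard flag is a maximal critical chain, and $K_j=K_{S_j}$. Lemma \ref{shift}, applied to $X_A$ and $(X_{A\setminus\{i\}},K_A)$, gives
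\begin{equation}\label{rec}
H(X_i\mid X_{A\setminus\{i\}})\le H(K_A)+5\qquad(i\in A).
\end{equation}
In particular $H(K_{\{i\}})=H(X_i)+O(1)$.

We say that a functional $\Psi(X,X')$ of a longer vector {\em represents} $\Phi(X)$ if there is a constant $C$ with two properties:
\begin{itemize}
\item $\Psi(X,X')\ge\Phi(X)-C$ for all $(X,X')$;
\item for every $X$ there is a function $X'$ of $X$ with $\Psi(X,X')\le\Phi(X)+C$.
\end{itemize}
This relation is transitive, and it preserves boundedness from below in both directions. We shall represent (\ref{Phi}) by a positive multiple of $\cF$ in three steps. Theorem \ref{T5} then follows from Theorem \ref{T1}, and its last sentence from Lemma \ref{code}.

\medskip
{\em Step 1. Removing the matrices.} Adjoin new coordinates one at a time. Each is intended to be minus the sum of at most two earlier coordinates, so its defining relation has the form $\Sigma_A=0$. Begin with $X_0$, intended to be $-X_1$, with defining set $A_0=\{0,1\}$. Continue until, for each $\nu$, some set $A_\nu$ of coordinates is intended to carry the entries of $L_\nu X$. Let $\mathcal D$ be the family of defining sets.

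For arbitrary values of the new coordinates, $X_{A_\nu}$ and $L_\nu X$ determine each other once the sums $\Sigma_A$, $A\in\mathcal D$, are known. So their entropies differ by at most $\sum_{\mathcal D}H(\Sigma_A)$. The variable $\iota(X_{A_0})-\iota(X_1)$ is nonnegative, with mean at most $H(\Sigma_{A_0})+1$. By (\ref{geo}), $H(K_{A_0})\le H(\iota(X_1))+2H(\Sigma_{A_0})+2$. It follows that
\[
\Phi_1=\sum_\nu a_\nu H(X_{A_\nu})+(q+2)\sum_{A\in\mathcal D}H(\Sigma_A)-\gamma H(K_{A_0})
\]
represents $\Phi$, since $\Phi_1=\Phi$ when all defining relations hold.

\medskip
{\em Step 2. A normal form.} Call
\[
N_A(\eta,b,c)=\eta H(X_A)+bH(\Sigma_A)+cH(K_A)
\]
a {\em normal term} if $\eta$ is a fixed positive integer and $b,c\ge-\eta$ are rational affine functions of $(a,\gamma)$. Note that $N_{\{i\}}(1,-1,-1)=-H(X_i)+O(1)$.

Adding and subtracting $H(X_A)$ for $A\in\mathcal D$, we write $\Phi_1$ as a sum of normal terms and of $Q$ further terms $\alpha H(X_A)$ with $|\alpha|\le1$. Give every coordinate $X_i$ a partner $\tilde X_i$, and let $A^+$ consist of $A$ and its partners. Replace each further term by $N_{A^+}(2,-1,\alpha-1)$, and add $Q\sum_iH(\tilde X_i\mid X_i)$. Up to $O(1)$, the result is a sum $N$ of normal terms. Since $\Sigma_{A^+}$ and $K_{A^+}$ are functions of $X_{A^+}$,
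\[
N_{A^+}(2,-1,\alpha-1)\ge\alpha H(X_{A^+})\ge\alpha H(X_A)-\sum_iH(\tilde X_i\mid X_i).
\]
If $\tilde X_i=M^{i+1}X_i$ with $M$ large, then each of $\Sigma_{A^+}$ and $K_{A^+}$ determines $X_A$, and equality holds throughout. Thus $N$ represents $\Phi_1$.

\medskip
{\em Step 3. The datum.} Rename the variables of $N$ as $X_1,\dots,X_n$. Up to $O(1)$, the functional $N-2\sum_iH(X_i)$ is again a sum of normal terms. Write this sum as $\sum_AN_A(\eta_A,b_A,c_A)$, where a set may occur several times.

Let $T=(X,Y,Y',Z)\in\Z^{3n+1}$, and let $\Omega$ be the set of all its coordinates. Let $\mathcal P$ consist of the $2n$ pairs of coordinates $\{X_i,Y_i\}$ and $\{X_i,Y_i'\}$. Put
\[
\Pi=H(K_\Omega)+\sum_{P\in\mathcal P}H(K_P).
\]
We write $\approx$ for equality up to an error of at most $C\Pi+O(1)$. In each instance below, $C$ is obtained by counting terms, so it is computable.

By (\ref{rec}), each member of a pair has entropy at most $\Pi+5$ given the other. Hence $H(T_P)\approx H(X_i)$ if $P$ contains $X_i$. Also $H(T\mid T_{S^c})\approx0$ whenever $S$ is one of the sets $A$ or $P$. For such $S$ we get $I(T_S;T_{S^c})\approx H(T_S)$. Moreover,
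\[
K_\Omega=K_{A^c}+\Sigma_A+\big(\iota(T)-\iota(T_{A^c})\big).
\]
The last bracket is nonnegative, with mean at most $H(T\mid T_{A^c})+1$. So (\ref{geo}) gives $H(K_{A^c})\approx H(\Sigma_A)$. Altogether,
\[
G(T):=\sum_A\big[\eta_AI(T_A;T_{A^c})+b_AH(K_{A^c})+c_AH(K_A)\big]+\sum_{P\in\mathcal P}I(T_P;T_{P^c})\approx N(X).
\]
Therefore $G+M\Pi\ge N-O(1)$ for a computable integer $M$. On the other hand, $\Pi=0$ for the choice
\[
Y_i=Y_i'=-X_i-\iota(X_i),\qquad Z=-\iota(X)-\sum_i(X_i+Y_i+Y_i').
\]
So $G+M\Pi$ represents $N$.

Take a small rational $\varepsilon>0$, and put $\tau=\frac12\big(1-\varepsilon(2n+\sum_A\eta_A)\big)$. Define the datum and the exponents by
\[
\begin{array}{c|ccccc}
S_j&A&A^c&P&P^c&\Omega\ \text{(twice)}\\\hline
\theta_j&\varepsilon\eta_A&\varepsilon\eta_A&\varepsilon&\varepsilon&\tau\\
\rho_j&\varepsilon(\eta_A+c_A)&\varepsilon(\eta_A+b_A)&\varepsilon(1+M)&\varepsilon&\tau+\varepsilon M/2
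\end{array}
\]
Every coordinate is covered with total weight $1$. For small $\varepsilon$ we have $0<\theta_j<1$ and $0\le\rho_j\le1$ for all $(a,\gamma)$. By (\ref{split}), $\cF=\varepsilon(G+M\Pi)$. This completes the proof.\hfill$\Box$

\section{Proof of Theorem \ref{T6}}

We keep the construction of \S7. Since $\cF/\varepsilon$ represents $\Phi$, (\ref{logE}) shows that $\rho(a,\gamma)\in\cE$ if and only if $\Phi(X)\ge-C\log(2+H(X))$ for all $X$.

\medskip
{\em Part $(a)$.} Take $\Phi=-H(\iota(X_1))$. It has a logarithmic lower bound by (\ref{geo}). Now choose $\kappa$ uniformly from $\{1,\dots,M\}$, and then $X_1$ uniformly from the integers in $[2^\kappa,2^{\kappa+1})$. Then $\iota(X_1)=\kappa+\lfloor\log M\rfloor$, so
\begin{equation}\label{mix}
H(\iota(X_1))=\log M.
\end{equation}
Thus $\Phi$ is not bounded below, and $\rho(0,1)\in\cE\setminus\cR$.

\medskip
{\em Part $(b)$.} Let the $L_\nu$ be the fifteen nonzero coordinate projections of $\Z^4$. By Lemma \ref{code}, the preimages of $\cR$ and of $\cE$ under $a\mapsto\rho(a,0)$ coincide. Both equal the intersection of $[-1,1]^{15}$ with the cone of valid linear information inequalities in four variables. Mat\'u\v s \cite{matus} proved that this cone is not polyhedral.

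\medskip
{\em Part $(c)$.} Consider a finite alphabet $\mathcal A$, finitely many relations of the form $ab=c$ between letters, and two letters $a_0,b_0$. Call such an instance {\em positive} if $a_0=b_0$ follows from the relations. Call it {\em negative} if the relations hold with $a_0\ne b_0$ in some finite semigroup. No algorithm separates positive from negative instances (Lemma \ref{insep}).

To an instance we attach the integer variables $X_1$, $W=(\xi,(\eta_a)_{a\in\mathcal A})$ and $W'=(\xi',(\eta'_a)_{a\in\mathcal A})$, which together form $X$, and the functional
\begin{align*}
F(X)={}&I(W;W')+I(\xi-\xi';\xi')+\sum_a\big[I(\xi'-\eta_a;\eta_a)+H(\eta_a-\eta_a'\mid\xi-\xi')\big]\\
&+\sum_{ab=c}H(\eta_b'-\eta_c\mid\xi'-\eta_a)+H(X_1\mid\eta_{a_0}-\eta_{b_0}).
\end{align*}
All terms are nonnegative. Expand $F$ as an integer combination of entropies $H(L_\nu X)$, and let $\sigma$ be the sum of the absolute values of the coefficients. Then
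\[
\Phi=\frac{F}{\sigma+1}-H(\iota(X_1))
\]
has the form (\ref{Phi}). By Theorem \ref{T5}, part $(c)$ follows from the next two lemmas.

\begin{lemma}
For a negative instance, $\Phi$ is not bounded below.
\end{lemma}

\begin{proof}
Adjoin an identity to the finite semigroup and call the result $\Gamma$. For $k\ge1$, let $\xi$ be uniform on $\{0,\dots,2^k-1\}^\Gamma$, and put $\eta_a(g)=\xi(ag)$. Let $W'$ be an independent copy of $W$. Let $X_1\in[2^k,2^{k+1})$ be congruent to $\xi(a_0)-\xi(b_0)$ modulo $2^k$. Since $a_0\neq b_0$ in $\Gamma$, $X_1$ is uniform on that range.

We have $(\eta_a-\eta_a')(g)=(\xi-\xi')(ag)$. If $ab=c$, then $(\eta_b'-\eta_c)(g)=(\xi'-\eta_a)(bg)$. Also $X_1$ is determined by $(\eta_{a_0}-\eta_{b_0})(1)$. So the conditional entropies in $F$ vanish, as does $I(W;W')$. Furthermore
\[
I(\xi'-\eta_a;\eta_a)=H(\xi'-\eta_a)-H(\xi')\le|\Gamma|,
\]
and likewise $I(\xi-\xi';\xi')\le|\Gamma|$. Encode $\Z^\Gamma$ in $\Z$ as in Lemma \ref{code}, leaving $X_1$ unchanged. We obtain vectors $X^{(k)}$ with $F(X^{(k)})\le C$ uniformly in $k$.

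Let $X=X^{(\kappa)}$ with $\kappa$ uniform on $\{1,\dots,M\}$. Conditioning on $\kappa$ changes each entropy by at most $\log M$, so $F(X)\le C+\sigma\log M$. By (\ref{mix}), $\Phi(X)\le C-(\log M)/(\sigma+1)$.
\end{proof}

\begin{lemma}
For a positive instance, $H(X_1)\le CF(X)$ for all $X$. Consequently $\Phi$ is bounded below.
\end{lemma}

\begin{proof}
The second statement follows from the first and the bound $H(\iota(X_1))\le\log(1+H(X_1))+3$. To prove the first, put $\epsilon=F(X)$. Fix a derivation of $a_0=b_0$. Let $\mathcal V$ be the set of all words, including the empty word $\varnothing$, that are no longer than the longest word in the derivation. Put $N=|\mathcal V|$. Constants may depend on the derivation.

We use conditionally independent copies, as in Zhang-Yeung \cite{ZY}. Take copies $W^v$, $v\in\mathcal V$, of $W$ that are conditionally independent given $W'$. Call this family $\mathbf W$. Then take copies $W'^v$, $v\in\mathcal V$, of $W'$ that are conditionally independent given $\mathbf W$. Every pair $(W^u,W'^v)$ has the law of $(W,W')$. Since $I(W;W')\le\epsilon$,
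\[
H(\mathbf W)\ge NH(W)-N\epsilon,\qquad H(W'\mid\mathbf W)\ge H(W')-N\epsilon.
\]
So the joint entropy of the $2N$ vectors is within $C\epsilon$ of the sum of their entropies. Order them by the length of $v$, with $W'^v$ before $W^v$. Each vector then has mutual information at most $C\epsilon$ with the family of its predecessors.

Let $\mathcal Z$ be the list of all differences
\[
\xi'^{\,va}-\eta_a^v,\qquad\xi^{va}-\xi'^{\,va}\qquad(va\in\mathcal V,\ a\in\mathcal A).
\]
Each has the form $\alpha-\beta$, where $\alpha$ is a coordinate of one vector and $\beta$ is a coordinate of an earlier one. Different entries take $\alpha$ from different vectors, and $I(\alpha-\beta;\beta)\le\epsilon$ by the definition of $F$. Conditioning on all vectors before that of $\alpha$, we find
\[
H(\alpha-\beta\mid\text{predecessors})\ge H(\alpha)-C\epsilon\ge H(\alpha-\beta\mid\beta)-C\epsilon\ge H(\alpha-\beta)-C\epsilon.
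\]
These predecessors determine $W^\varnothing$ and the earlier entries of $\mathcal Z$. The chain rule therefore gives
\begin{equation}\label{ind}
I(\mathcal Z;W^\varnothing)\le C\epsilon.
\end{equation}

Write $\alpha\equiv\beta$ if $H(\alpha-\beta\mid\mathcal Z)\le C\epsilon$. This relation is transitive at the cost of enlarging $C$, which will happen only boundedly often. By construction $\xi^{va}\equiv\xi'^{\,va}\equiv\eta_a^v$. The conditional entropies in $F$ give two rules:
\[
\xi^u\equiv\xi'^{\,v}\ \Longrightarrow\ \eta_a^u\equiv\eta_a'^{\,v},\qquad\qquad
\xi'^{\,u}\equiv\eta_a^v\ \Longrightarrow\ \eta_b'^{\,u}\equiv\eta_c^v\quad\text{if }ab=c.
\]
In what follows all words are assumed to lie in $\mathcal V$. For nonempty $v$, the first rule gives $\eta_a'^{\,v}\equiv\eta_a^v\equiv\xi^{va}$. By the same rule, if $u,v$ are nonempty and $\xi^u\equiv\xi^v$, then $\xi^{ua}\equiv\xi^{va}$. The second rule with $u=va$ gives
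\[
\xi^{vab}\equiv\eta_b'^{\,va}\equiv\eta_c^v\equiv\xi^{vc}.
\]
Hence $\xi^{vabw}\equiv\xi^{vcw}$ for every relation $ab=c$ and all words $v,w$. Following the derivation, we get $\eta_{a_0}^\varnothing\equiv\xi^{a_0}\equiv\xi^{b_0}\equiv\eta_{b_0}^\varnothing$. By (\ref{ind}), $H(\eta_{a_0}-\eta_{b_0})\le C\epsilon$. The last term of $F$ now gives $H(X_1)\le C\epsilon$.
\end{proof}

\section{Appendix}

The following fact goes back to Gurevich and Lewis \cite{GL}. We include a short proof of the form used above.

\begin{lemma}\label{insep}
There is no algorithm that halts on all instances, answers yes on all positive instances, and answers no on all negative instances.
\end{lemma}

\begin{proof}
No algorithm separates the Turing machines that accept the empty input from those that halt and reject it. Write a machine in the usual way as a finite set of rewriting rules $u\to v$ on configuration words. The rules and their inverses preserve the set of configurations. Each configuration has at most one successor, and none if it is in the accepting state $q_+$ or the rejecting state. Let $w_0$ be the initial configuration.

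Add a letter $z$ that commutes with all letters. Impose $u=vz$ for each rule, and $q_+a=aq_+=q_+$ for each letter $a$. If the machine accepts, then $w_0=q_+$ follows from these relations.

Suppose that it rejects after $n$ steps. Let $\mathcal K$ be the set of words obtained, for some $0\le k\le n$, by inserting $k$ letters $z$ into a configuration that reaches the same final configuration in exactly $n-k$ steps. This set is finite and contains $w_0$. None of its words contains $q_+$, and it is closed under the relations in both directions. The set of subwords of members of $\mathcal K$ is therefore finite and closed under the relations. The remaining words form an ideal. Collapsing that ideal to zero gives a finite semigroup satisfying the relations, in which $w_0\ne0=q_+$.

Finally, introduce a letter for each nonempty prefix of $w_0$ and of each side of a relation, defined by a relation of the form $ab=c$. Identify the letters that name the two sides of an original relation. This presents the same semigroup in the required form, with $a_0$ naming $w_0$ and $b_0$ naming $q_+$.
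\end{proof}

\end{document}
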